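\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{variant}[theorem]{Variant}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Db}{\overline{D}}
\newcommand{\noi}{\noindent}
\DeclareMathOperator{\capa}{cap}

\title{Weak Factorization in Bergman Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section*{Introduction}

In this note we determine the bounded plane domains on which every integrable holomorphic function is a sum of products of square integrable ones. We also show that in several variables this property can fail on a smooth pseudoconvex domain of finite type.

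Given a bounded domain $\Omega\subset\CC^n$, write $A^p$ for the space of holomorphic functions in $L^p(\Omega)$. The \textit{weak product} of $A^2$ with itself is
\[ A^2\odot A^2 \ =\ \Big\{\sum g_jh_j \ :\ \sum\|g_j\|_2\|h_j\|_2<\infty\Big\}\ \subseteq\ A^1 . \]
Its elements are the restrictions to the diagonal of the holomorphic trace class kernels on $\Omega\times\Omega$. One says that \textit{weak factorization} holds if $A^2\odot A^2=A^1$. The bounded functionals on $A^2\odot A^2$ are the \textit{Hankel forms}, and $\Omega$ has the \textit{Nehari property} if each of them is given by $(g,h)\mapsto\int gh\,\mu$ for some $\mu\in L^\infty(\Omega)$. Weak factorization implies the Nehari property.

Factorization was proved for the ball by Coifman, Rochberg and Weiss \cite{CRW}, for the disc with a single product by Horowitz \cite{Hor}, and for symmetric domains by Coifman and Rochberg \cite{CR}. See \cite{JPR} for a general framework and \cite{PZ} for other exponents. The Hardy space theorem of \cite{CRW} has been extended to strictly pseudoconvex domains \cite{KL} and to convex domains of finite type \cite{BPS}, \cite{GP}. These proofs rely on homogeneity or on precise kernel estimates. They leave open which domains have the property, and as far as we know this has not been decided either in the plane or for domains of finite type.

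In the plane there is a complete answer. Let $K(z)$ denote the Bergman kernel on the diagonal, and $\capa$ the logarithmic capacity.

\begin{thmA}
Let $\Omega\subset\CC$ be a bounded domain and $E=\CC\setminus\Omega$. The following are equivalent.
\begin{enumerate}
\item[(i)] $A^1=A^2\odot A^2$.
\item[(ii)] There is a constant $B$ such that $|f(z)|\le B\,K(z)\,\|f\|_1$ for all $f\in A^1$ and $z\in\Omega$.
\item[(iii)] There is a constant $\kappa\geq1$ with the following property. If $a,b,c\in E$ are distinct, with largest mutual distance $\ell$ and smallest mutual distance $\delta\ell$, then for $0<t\le\delta/2$
\[ \capa\big(E\cap\Db(a,t\ell)\big)\ \ge\ t^\kappa\ell
\quad\text{and}\quad
E\cap\{\,\ell/t\le|z-a|\le\ell/t^{\kappa}\,\}\neq\emptyset . \]
\end{enumerate}
\end{thmA}

\noi Condition (ii) says that the $L^1$ Bergman kernel of \cite{CZ} is comparable to the usual one. By a theorem of Pommerenke \cite{Pom}, (iii) holds when the boundary is uniformly perfect, hence for every simply connected domain. But it also holds for some domains bounded by a circle and a Cantor set of dimension zero. Theorem A yields as well a characterization of the Nehari property (Corollary \ref{nehari}).

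In higher dimensions no smoothness assumption is sufficient:

\begin{thmB}
The domain
\[ \Omega\ =\ \big\{\,|w|^2+|z_1|^{12}+|z_1|^6|z_2|^4+|z_2|^{12}<1\,\big\}\ \subset\ \CC^3 \]
is bounded and pseudoconvex, with smooth real algebraic boundary of finite type. If $p_1,p_2,q\in[1,\infty)$ and $1/p_1+1/p_2=1/q$, then $A^{p_1}\odot A^{p_2}$ is not closed in $A^q$. In particular weak factorization and the Nehari property both fail. The same is true for the Hardy spaces of $\Omega$.
\end{thmB}

\noi We do not obtain a characterization in dimensions $n\ge2$.

There are three sections. In \S1 we show that a functional on $A^1$ is controlled by its values on rational functions with three poles, and we turn such a function into a product by spreading out its poles. This gives (iii)$\Rightarrow$(i). The remaining implications, together with examples, occupy \S2. Theorem B is proved in \S3, which can be read independently.

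\section{Notation and Conventions}

\noi (0.1). $\Db(a,r)$ is a closed disc and $dA$ is area. The letter $C$ denotes a positive constant that may change from line to line. Recall that $K(z)=\sup\{|g(z)|^2: g\in A^2,\ \|g\|_2\le1\}$.

\smallskip
\noi (0.2). The space $A^{p_1}\odot A^{p_2}$ is defined as above. It is normed by $\|f\|_\odot=\inf\sum\|g_j\|_{p_1}\|h_j\|_{p_2}$, the infimum being over all representations of $f$. As a quotient of a projective tensor product it is a Banach space. By the closed range theorem, the Nehari property holds if and only if $A^2\odot A^2$ is closed in $A^1$.

\smallskip
\noi (0.3). We use some classical potential theory \cite{Lan}, \cite{Ran}. Put $I(\sigma)=\iint\log\frac1{|x-y|}\,d\sigma d\sigma$. For a compact set $F$, $\log(1/\capa F)$ is the minimum of $I$ over probability measures on $F$. If $\sigma$ is a difference of two compactly supported probability measures of finite energy, then $\widehat\sigma(z)=\int(z-x)^{-1}d\sigma(x)$ satisfies
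\begin{equation}\label{energy}
\int_\CC|\widehat\sigma|^2\,dA=2\pi I(\sigma).
\end{equation}
If $F_1$ and $F_2$ are at distance at least $s$, then averaging their equilibrium measures gives
\begin{equation}\label{twosets}
\capa(F_1\cup F_2)\ \ge\ s^{1/2}(\capa F_1)^{1/4}(\capa F_2)^{1/4}.
\end{equation}
Finally, let $F\subseteq\Db(0,\frac14)$, and let $u$ range over the test functions on the unit disc that equal $1$ near $F$. Then
\begin{equation}\label{condenser}
\inf_u\int|\nabla u|^2\,dA\ \le\ \frac{4\pi}{\log(1/\capa F)}.
\end{equation}
Indeed, the infimum is $2\pi$ divided by the minimal Green energy of $F$, and on $F\times F$ the Green function is at least $\frac12\log\frac1{|x-y|}$.

\section{Rational Functions and Products}

Here $\Omega\subset\CC$ is a bounded domain with complement $E$, and constants are absolute unless we say otherwise. We work with the functions
\[ \Phi(a,b,c)\ =\ \frac1{z-a}\Big(\frac1{z-b}-\frac1{z-c}\Big)\ =\ \frac{b-c}{(z-a)(z-b)(z-c)} . \]

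\begin{lemma}\label{three}
If the distinct points $a,b,c$ have largest mutual distance $\ell$ and smallest $\delta\ell$, then
\[ \int_\CC\frac{dA}{|(z-a)(z-b)(z-c)|}\ \le\ \frac C\ell\,\log\frac2\delta . \]
In particular,
\begin{equation}\label{small}
\|\Phi(a,b,c)\|_{L^1(\CC)}\le C\Big(\frac{|b-c|}{|a-b|}\Big)^{1/2}\qquad\text{if }\ |b-c|\le\tfrac12|a-b| .
\end{equation}
\end{lemma}

\begin{proof}
We may take $\ell=1$, $a=0$ and $|b|=\delta$, so that $|c|,|c-b|\ge\frac12$. The integrand is at most $4|z|^{-3}$ for $|z|\ge2$, and at most $16/|z-c|$ on $\Db(c,\frac14)$. Elsewhere it is at most $4/(|z||z-b|)$, whose integral over $\Db(0,2)$ is at most $C\log(2/\delta)$. For (\ref{small}), use $\delta\log(2/\delta)\le C\sqrt\delta$.
\end{proof}

The next statement is in essence an extension theorem for vector fields of bounded cross-ratio distortion, of the kind studied by Earle, Gardiner and Lakic \cite{EGL}. We include a proof of the form that we need. It combines Whitney's construction \cite{Ste} with the potentials and cut-off functions of Ahlfors \cite{Ahl} and Bers \cite{Bers}.

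\begin{proposition}\label{atoms}
Let $\Lambda$ be a bounded functional on $A^1$. Suppose that
\[ |\Lambda\Phi(a,b,c)|\ \le\ N\Big(1+\log\frac{|a-c|}{|a-b|}\Big) \]
for all $a,b,c\in E$ with $0<|a-b|\le|a-c|$. Then $\|\Lambda\|\le C_0N$, where $C_0$ is an absolute constant.
\end{proposition}

\begin{proof}
Write $\Lambda f=\int_\Omega f\mu\,dA$ with $\mu$ bounded, and put $v(a)=\int_\Omega\mu(z)(z-a)^{-1}dA$ for $a\in\CC$. Then $\dbar v=-\pi\mu$ on $\Omega$. For distinct $a,b\in E$ set
\[ [a,b]=\frac{v(a)-v(b)}{a-b},\qquad\text{so that}\qquad [a,b]-[a,c]=\Lambda\Phi(a,b,c). \]

We first extend these slopes to all positions and scales. On $\CC\times(0,\infty)$ we use the metric (cf.\ \cite{BS})
\[ \mathbf d\big((a,r),(a',r')\big)=\log\frac{\big(|a-a'|+\max(r,r')\big)^2}{rr'} , \]
and we put $x_{ab}=(a,|a-b|)$. We claim that
\begin{equation}\label{coarse}
\big|[a,b]-[a',b']\big|\ \le\ N\big(5+\mathbf d(x_{ab},x_{a'b'})\big).
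\end{equation}
Say $r=|a-b|\le r'=|a'-b'|$, and let $R=|a-a'|+r'$. One of $a',b'$, call it $c$, satisfies $R/3\le|a-c|\le R$. Compare $[a,b]$ with $[a,c]=[c,a]$, and then the latter with $[a',b']$. The hypothesis bounds the sum of the two differences by $N(2+2\log3+\log(R/r)+\log(R/r'))$, which gives (\ref{coarse}).

By (\ref{coarse}), McShane's formula $x\mapsto\inf_{a,b}\big(\operatorname{Re}[a,b]+N\mathbf d(x,x_{ab})\big)$ defines a finite $N$-Lipschitz function whose value at $x_{ab}$ is within $5N$ of $\operatorname{Re}[a,b]$. Treating imaginary parts likewise, we get a complex function $s$ with
\begin{equation}\label{slope}
|s(x)-s(x')|\le2N\,\mathbf d(x,x'),\qquad\big|s(x_{ab})-[a,b]\big|\le10N .
\end{equation}

Let $\rho(z)$ be the distance from $z$ to $E$. Take a Whitney partition of unity $\{\chi_j\}$ on $\Omega$. Thus $\chi_j$ is supported in $\Db(z_j,r_j/2)$ where $r_j=\rho(z_j)$, the supports have bounded overlap, and $|\nabla\chi_j|\le C/r_j$. Choose $a_j\in E$ with $|a_j-z_j|=r_j$, and set
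\[ s_j=s(a_j,r_j),\qquad\lambda_j(z)=v(a_j)+s_j(z-a_j),\qquad V=\sum\chi_j\lambda_j . \]
If $z$ lies in the supports of $\chi_j$ and $\chi_k$, then $r_j$ and $r_k$ are comparable to $\rho(z)$, and $|a_j-a_k|\le C\rho(z)$. Moreover
\[ \lambda_j(z)-\lambda_k(z)=\big([a_j,a_k]-s_j\big)(a_j-a_k)+(s_j-s_k)(z-a_k), \]
the first term being absent if $a_j=a_k$. By (\ref{slope}) that term is at most
\[ CN\,|a_j-a_k|\,\Big(1+\Big|\log\frac{r_j}{|a_j-a_k|}\Big|\Big)\ \le\ CN\rho(z), \]
and the second term is also at most $CN\rho(z)$. Since $\dbar V=\sum_j(\lambda_j-\lambda_k)\dbar\chi_j$, we obtain $|\dbar V|\le CN$ on $\Omega$.

It now suffices to prove that $\Lambda f=-\frac1\pi\int f\,\dbar V\,dA$ for $f\in A^1$. In other words, we need $\int f\,\dbar W\,dA=0$ for $W=v-V$. Let $L=10\operatorname{diam}\Omega$. The Cauchy transform $v$ of a bounded function has modulus of continuity $O(r\log(L/r))$ on $\overline\Omega$, and $s_j=O(\log(L/r_j))$ by (\ref{slope}). Hence $|W|\le C'\rho\log(L/\rho)$, where $C'$ may depend on $\Omega$, $\mu$ and $N$. The Lipschitz functions
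\[ \eta_k=\max\Big(0,\ \min\Big(1,\ 2-\frac1k\log\log\frac L\rho\Big)\Big) \]
have compact support in $\Omega$, tend to $1$, and satisfy $|\nabla\eta_k|\le\big(k\rho\log(L/\rho)\big)^{-1}$. Therefore
\[ \Big|\int f\eta_k\,\dbar W\,dA\Big|=\Big|\int fW\,\dbar\eta_k\,dA\Big|\le\frac{C'}k\|f\|_1 . \]
As $\dbar W$ is bounded, we conclude by letting $k\to\infty$.
\end{proof}

The function $\Phi(a,b,c)$ is already a product, but its factors need not be square integrable. We correct this by replacing each pole, including the one at infinity, with a measure.

\begin{lemma}\label{smear}
Let $a,b,c,\ell,\delta$ be as in Lemma \ref{three}, and let $0<t\le\delta/100$. Let $\alpha,\beta,\gamma$ be probability measures on the closed discs of radius $t\ell$ about $a,b,c$. Let $\nu$ be a compactly supported probability measure on $\{|z-a|\ge\ell/(2t)\}$. Then $g=\widehat\alpha-\widehat\nu$ and $h=\widehat\beta-\widehat\gamma$ satisfy
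\[ \|\Phi(a,b,c)-gh\|_{L^1(\CC)}\ \le\ C\sqrt{t/\delta} . \]
\end{lemma}

\begin{proof}
The product $gh$ is the average of $\Phi(a',b',c')-\Phi(e',b',c')$, where $(a',b',c',e')$ is distributed according to $\alpha\times\beta\times\gamma\times\nu$. Subtracting this function from $\Phi(a,b,c)$ leaves
\[ \Phi(a,b,b')+\Phi(a,c',c)+\Phi(b',a,a')-\Phi(c',a,a')+\Phi(e',b',c') . \]
Estimate (\ref{small}) applies to each of the five terms, with ratio at most $8t/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem A, {\rm(iii)$\Rightarrow$(i)}]
Let $\Lambda$ be a bounded functional on $A^1$, and put $H=\sup|\Lambda(gh)|$, where $g,h$ range over the unit ball of $A^2$. We will show that $\|\Lambda\|\le C_\kappa H$, where $C_\kappa$ denotes a constant depending only on $\kappa$. The adjoint of the inclusion $A^2\odot A^2\to A^1$ is then bounded below, so the inclusion is onto.

Fix $\eps\le1/100$, and take $a,b,c\in E$ with $0<|a-b|\le|a-c|$. If $|b-c|\le\eps|a-b|$, then $|\Lambda\Phi(a,b,c)|\le C\sqrt\eps\,\|\Lambda\|$ by (\ref{small}). Otherwise define $\ell$ and $\delta$ as usual, and set $t=\eps\delta$. Then
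\begin{equation}\label{logt}
\log\frac1t\ \le\ \log\frac2{\eps^2}+\log\frac{|a-c|}{|a-b|} .
\end{equation}
Let $\alpha,\beta,\gamma$ be the equilibrium measures of the parts of $E$ in the closed discs of radius $t\ell$ about $a,b,c$. These sets have capacity at least $t^\kappa\ell$.

By (iii) there is also a point $e\in E$ with $\ell/t\le|e-a|\le\ell/t^\kappa$. The triple $e,a,b$ has smallest distance $|a-b|\geq 2t\ell$, and largest distance between $\ell$ and $2\ell/t^\kappa$. Applying (iii) to it gives
\[ \capa\big(E\cap\Db(e,t\ell)\big)\ \ge\ (t^{\kappa+1}/2)^\kappa\,\ell . \]
Let $\nu$ be the equilibrium measure of this set.

All four measures have energy at most $\log(1/\ell)+C_\kappa\log(1/t)$, and they live on a set of diameter at most $4\ell/t^\kappa$. Hence $I(\alpha-\nu)$ and $I(\beta-\gamma)$ are at most $C_\kappa\log(1/t)$. By (\ref{energy}), the functions $g,h$ of Lemma \ref{smear} lie in $A^2$, with $\|g\|_2\|h\|_2\le C_\kappa\log(1/t)$. Thus
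\[ |\Lambda\Phi(a,b,c)|\ \le\ C_\kappa H\log(1/t)+C\sqrt\eps\,\|\Lambda\| . \]
In view of (\ref{logt}), Proposition \ref{atoms} now gives
\[ \|\Lambda\|\ \le\ C_0\big(C_\kappa H\log(2/\eps^2)+C\sqrt\eps\,\|\Lambda\|\big). \]
Choosing $\eps$ with $C_0C\sqrt\eps\le\frac12$ finishes the proof.
\end{proof}

\section{The Bergman Kernel and Capacity}

The implication (i)$\Rightarrow$(ii) follows from the open mapping theorem, because $|f(z)|\le K(z)\|f\|_\odot$. This section proves (ii)$\Rightarrow$(iii).

If we regard $A^2$ as a space of $1$-forms and $A^1$ as a space of quadratic differentials, then (ii) is conformally invariant, constant included. So in the next two lemmas we let $\Omega$ be any plane domain, possibly unbounded, that satisfies (ii) and whose complement $E$ contains $0$ and $1$. Constants depend only on $B$. For $d\ne0,1$ put
\[ m(d)=\min\big(|d|,\ |d-1|,\ 1/|d|\big)\ \in\ (0,1]. \]

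Suppose that $g$ is holomorphic, with $L^2$ norm at most $1$, on an annulus $r<|z|<R$ where $R\ge4r$. Split its Laurent series as $g=g_++g_{-1}z^{-1}+g_-$, where $g_+$ contains the non-negative powers and $g_-$ the powers $\le-2$. Orthogonality of the monomials gives
\begin{equation}\label{laurent}
\begin{gathered}
|g_{-1}|^2\le\frac1{2\pi\log(R/r)},\\
|g_+(z)|\le\frac CR\ \ \text{for }|z|\le\frac R2,\qquad|g_-(z)|\le\frac{Cr}{|z|^2}\ \ \text{for }|z|\ge2r .
\end{gathered}
\end{equation}

We use (ii) only inside long annuli, where it is tested at two different radii.

\begin{lemma}\label{gap}
There is a constant $T_0\geq 2$ with the following property. Suppose that $T\ge T_0$ and $\{e^{-T}<|z|<1\}\subseteq\Omega$.
\begin{enumerate}
\item[(a)] For every $d\in E\setminus\{0,1\}$ one has $T\le C\log(2/m(d))$.
\item[(b)] If $E$ meets the circle $|z|=e^{-T}$, then $\capa\big(E\cap\Db(0,e^{-T})\big)\ge e^{-CT}$.
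\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in A^2$ with $\|g\|_2\le1$, and split it as above on the given annulus.

(a) Let $m$ be the supremum of $m(d)$ over $E\setminus\{0,1\}$, and let $M=\log(2/m)$. We must show that $T\le CM$. We first check that
\begin{equation}\label{pants}
|g_+(z)|\le CM^{-1/2}\qquad\text{for }|z|\le\tfrac14 .
\end{equation}
If $m\ge1/100$ this is contained in (\ref{laurent}). Otherwise we use that $E$ lies in the union of $\Db(0,m)$, $\Db(1,m)$ and $\{|z|\ge1/m\}$. By Cauchy's formula, off these sets $g$ is the sum of three functions: its principal part on $m<|z|<\frac12$, its principal part on $m<|z-1|<\frac12$, and its regular part on $2<|z|<1/m$. On the circle $|z|=\frac12$, (\ref{laurent}) bounds each of them by $C(M^{-1/2}+m)\le CM^{-1/2}$. As $g_+$ is the Cauchy integral of $g$ over that circle, (\ref{pants}) follows.

Choose $d\in E$ with $m(d)\ge m/2$. If $|d|\le e^{-T}$ then $T\le M$. So assume that $|d|\ge1$. We may also assume that $s=\sqrt{M/T}$ is at most $\frac14$. For $T_0$ large we have $s\ge2e^{-T}$, and (\ref{laurent}) and (\ref{pants}) give
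\[ |g(s)|\ \le\ C\Big(\frac1{\sqrt M}+\frac1{s\sqrt T}+\frac{e^{-T}}{s^2}\Big)\ \le\ \frac C{\sqrt M} . \]
Thus $K(s)\le C/M$. On the other hand $f=d/\big(z(z-1)(z-d)\big)$ has $|f(s)|\ge1/(2s)$, and $\|f\|_1\le CM$ by Lemma \ref{three}. So (ii) gives $1/s\le C$, as required.

(b) Let $F=E\cap\Db(0,e^{-T})$ and $Q=\log(1/\capa F)\in[T,\infty]$. For $u$ as in (\ref{condenser}), Stokes' formula gives $\pi|g_{-1}|=|\int g\,\dbar u\,dA|$. Hence $|g_{-1}|^2\le C/Q$. At the point $s=e^{-T/2}$, (\ref{laurent}) now yields $K(s)\le C(1+e^T/Q)$.

Take $d\in E$ with $|d|=e^{-T}$, and let $f=1/\big(z(z-1)(z-d)\big)$. Then $\|f\|_1\le CT$ and $|f(s)|\ge e^T/2$. So (ii) gives
\[ 1\ \le\ CT\big(e^{-T}+1/Q\big). \]
If $T_0$ is large, this forces $Q\le CT$.
\end{proof}

At scales where there is no long annulus, the set $E$ branches. This too forces a lower bound for the capacity, as in Pommerenke's theorem \cite{Pom}. The next proof combines the two mechanisms.

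\begin{lemma}\label{capacity}
If $d\in E\setminus\{0,1\}$ and $0<r\le m(d)/2$, then
\[ \capa\big(E\cap\Db(0,r)\big)\ \ge\ r^C . \]
\end{lemma}

\begin{proof}
Put $A=4e^{2T_0}$. Call a triple $(a,b,c)$ of distinct points of $E$ \textit{regular}, of \textit{size} $\rho=|a-b|$, if $2\rho\le|a-c|\le A\rho$. We first establish an alternative:
\begin{itemize}
\item[$(*)$] Either $\capa\big(E\cap\Db(0,r)\big)\ge r^C$, or there is a regular triple $(0,b,c)$ of size between $r/A$ and $r/4$.
\end{itemize}
The second case occurs if $E$ meets both of the annuli
\[ re^{-T_0}<|z|<r\qquad\text{and}\qquad r/A<|z|<re^{-T_0}/4 . \]
If $E$ misses one of them, enlarge it to a maximal annulus $Re^{-T}<|z|<R$ in $\Omega$. Here $T_0\le T\le\infty$, $r/A\le R\le1$ and $Re^{-T}\le r$. Pick $y\in E$ with $|y|=R$. Since $|d-1|\ge2r$, some $x\in\{1,d\}$ has $|x-y|\ge r$. Also $R\le|x|\le1/r$, so that $m(x/y)\ge r^2/A$.

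Now apply Lemma \ref{gap} to $y^{-1}\Omega$. Part (a) shows that $T$ is finite, and in fact $T\le C\log(1/r)$. By maximality $E$ meets the inner circle, so part (b) gives $\capa(E\cap\Db(0,r))\ge Re^{-CT}$. This is at least a fixed power of $r$, because $r\le\frac12$. Thus $(*)$ holds.

It remains to prove that $F=E\cap\Db(a,2\rho)$ has capacity at least $\rho/C$ for every regular triple $(a,b,c)$ of size $\rho\le1$. For $0<\eps<1$ write $F^\eps$ for the closed $\eps$-neighborhood of $F$. Let $S$ be the least non-negative number such that $\capa F^\eps\ge\rho e^{-S}$ for all these triples. It is finite, since $\capa F^\eps\ge\eps$.

If $\rho\le8\eps$, then $\capa F^\eps\ge\rho/8$. Suppose that $\rho>8\eps$, and put $r_0=1/(2A+2)\le\frac18$. For $x\in\{a,b\}$ let $G_x=(E\cap\Db(x,r_0\rho))^\eps$. These are two subsets of $F^\eps$ at distance at least $\rho/2$.

Consider the affine map taking $x$ to $0$ and the other of $a,b$ to $1$. It takes $c$ to a point with $m\ge2r_0$, so we can apply $(*)$ to the image domain with $r=r_0$. Either $\capa G_x\ge r_0^C\rho$, or there is a regular triple starting at $x$ with size between $r_0\rho/A$ and $r_0\rho/4$. In both cases $\capa G_x\ge\rho e^{-S}/C$. Then (\ref{twosets}) gives $\capa F^\eps\ge\rho e^{-S/2}/C$.

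We have shown that $S\le S/2+C$, so $S$ is bounded independently of $\eps$. Capacity is continuous along decreasing sequences of compact sets, and the Lemma follows on letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem A, {\rm(ii)$\Rightarrow$(iii)}]
Let $\Omega$ be bounded again, and take $a,b,c,t$ as in (iii). We may assume that $|a-b|\ge|a-c|$, so that $\ell/2\le|a-b|\le\ell$. Each of the maps
\[ z\mapsto\frac{z-a}{b-a},\qquad z\mapsto\frac{b-a}{z-a} \]
takes $\Omega$ to a plane domain omitting $0$ and $1$, and takes $c$ to a point with $m\ge\delta$.

For the first map, Lemma \ref{capacity} with $r=t$ gives $\capa(E\cap\Db(a,t\ell))\ge t^C\ell/2$. For the second take $r=t/2$. The capacity bound shows that the complement of the image contains a point of modulus between $(t/2)^C$ and $t/2$. Its preimage $e\in E$ satisfies $\ell/t\le|e-a|\le\ell(2/t)^C$. As $t\le\frac12$, (iii) follows.
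\end{proof}

The Nehari property differs from weak factorization only in that it ignores polar sets. Let $E^*$ be the closed set of those $a\in E$ for which $\capa(E\cap\Db(a,r))>0$ for all $r>0$.

\begin{corollary}\label{nehari}
A bounded domain $\Omega\subset\CC$ has the Nehari property if and only if $E^*$ satisfies condition {\rm(iii)} of Theorem A.
\end{corollary}

\begin{proof}
The set $E\setminus E^*$ is polar. So it has zero area and is removable for square integrable holomorphic functions \cite{Car}, and $E^*$ still has positive capacity near each of its points. We may therefore replace $\Omega$ by the bounded domain $\CC\setminus E^*$.

For any distinct $a,b,c\in E^*$ and any small $t$, the measures in Lemma \ref{smear} can now be chosen on $E^*$ with finite energy. Hence a functional on $A^1$ that kills all products kills every $\Phi(a,b,c)$, and it vanishes by Proposition \ref{atoms}. So $A^2\odot A^2$ is dense in $A^1$. It is therefore closed if and only if it equals $A^1$, and Theorem A applies.
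\end{proof}

\begin{example}
Remove from the unit disc the origin and the discs $\Db(2^{-k},2^{-k}/k)$ for $k\ge10$. Here $E^*=E$. Taking $a=2^{-k}$, $b=0$, $c=a/2$ and $t=\frac14$, one sees that (iii) fails. So the Nehari property fails.
\end{example}

\begin{example}
Let $\mathcal C\subset[0,1]$ be the symmetric Cantor set whose $2^k$ intervals of generation $k$ have length $\ell_k=4^{-k^2}$. It has dimension zero and is not uniformly perfect. Nevertheless weak factorization holds on $\Omega=\{|z|<2\}\setminus\mathcal C$.

It is enough to check (iii) for $a\in\mathcal C$. If $\ell<1$, then $b,c\in\mathcal C$, and we let $k$ be the generation of the smallest interval containing $a,b,c$. Two of these points share an interval of generation $k+1$, so $k\le\log(1/t)$. If $\ell\ge1$, put $k=0$. In either case $\ell\ge\ell_k/2$. For $R\ge\ell$ the annulus $R\le|z-a|\le C16^kR$ meets $E$, which gives the second half of (iii).

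The first half is clear if $t\ell\ge1$. Otherwise let $j$ be least with $\ell_j\le t\ell$. Then $j\le C\log(1/t)$ and $\ell_j\ge16^{-j}t\ell$. The natural probability measure on the piece of $\mathcal C$ of generation $j$ that contains $a$ has energy at most
\[ \sum_{i\ge0}2^{-i-1}\log\frac2{\ell_{j+i}}\ \le\ \log\frac1{\ell_j}+Cj . \]
So this piece has capacity at least $t^C\ell$.
\end{example}

\section{A Domain of Finite Type}

We turn to Theorem B. Write $\Omega=\{|w|^2+P(z)<1\}$, where
\[ P(z)=|z_1|^{12}+|z_1|^6|z_2|^4+|z_2|^{12} . \]
This is a variant of the example by which Herbort \cite{Her} showed that logarithms can appear in the growth of the Bergman kernel. The defining function is plurisubharmonic, and its radial derivative is positive on the boundary. So $\Omega$ is smooth and pseudoconvex. Its boundary is compact and real analytic, hence of finite type \cite{DF}, \cite{DA}.

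For $n\geq2$ the set $\{P<1/(2n)\}$ contains two polydiscs of different shapes:
\begin{align*}
\Pi_0&=\big\{|z_1|<\tfrac12n^{-1/9},\ |z_2|<\tfrac12n^{-1/12}\big\},\\
\Pi_1&=\big\{|z_1|<\tfrac12n^{-1/12},\ |z_2|<\tfrac12n^{-1/8}\big\}.
\end{align*}
Their volumes are constant multiples of $n^{-7/18}$ and $n^{-5/12}$. When a product is differentiated once in $z_1$, the derivative falls on only one factor. We estimate that factor on $\Pi_1$, and gain by estimating the other on the larger polydisc $\Pi_0$.

Put $f_n=z_1w^n$. Below, constants depend only on the exponents, and $\theta=\frac1{12}+\frac{17}{12q}$.

\begin{lemma}\label{upper}
One has $\|f_n\|_q\le Cn^{-\theta}(\log n)^{1/q}$.
\end{lemma}

\begin{proof}
For $0<\eps\le1$, integrating first in $z_2$ gives
\begin{align*}
\int_{\{P<\eps\}}|z_1|^q&\le C\eps^{(q-1)/12}\int_0^{\eps^{1/12}}x^2\min\big(\eps^{1/6},\ \eps^{1/2}x^{-3}\big)\,dx\\
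&\le C\eps^{(q+5)/12}\log(2/\eps).
\end{align*}
Summing over the shells $(k-1)/n\le P<k/n$ for $1\le k\le n$, we find that
\begin{equation}\label{laplace}
\int_{\{P<1\}}|z_1|^qe^{-nP/2}\ \le\ Cn^{-(q+5)/12}\log n .
\end{equation}
The integral of $|w|^{qn}$ over $|w|^2<1-P$ is at most $Cn^{-1}e^{-nP/2}$, and the Lemma follows.
\end{proof}

\begin{lemma}\label{lower}
In $A^{p_1}\odot A^{p_2}$ one has $\|f_n\|_\odot\ge C^{-1}n^{-\theta+\eta}$, where $\eta=1/\big(36\max(p_1,p_2)\big)$.
\end{lemma}

\begin{proof}
For $g\in A^p$ put $g_0(w)=g(0,w)$ and $g_1(w)=\frac{\partial g}{\partial z_1}(0,w)$. When $|w|\le1-1/(2n)$, the slice of $\Omega$ over $w$ contains $\Pi_0$ and $\Pi_1$. The mean value and Cauchy inequalities then give
\begin{equation}\label{slices}
\begin{aligned}
|g_0(w)|^p&\le Cn^{7/18}\int_{\Pi_0}|g(\cdot,w)|^p,\\
|g_1(w)|^p&\le Cn^{(p+5)/12}\int_{\Pi_1}|g(\cdot,w)|^p .
\end{aligned}
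\end{equation}
Let $M_p$ denote the $L^p$ mean on the circle $|w|=1-1/n$. Integrate (\ref{slices}) over $1-1/n\le|w|\le1-1/(2n)$. Since means increase with the radius, we get
\[ M_p(g_0)\le Cn^{\frac{17}{12p}-\frac1{36p}}\|g\|_p,\qquad M_p(g_1)\le Cn^{\frac1{12}+\frac{17}{12p}}\|g\|_p . \]
Let $\Lambda_nf$ be the Taylor coefficient of $z_1w^n$ in $f$. As $(1-1/n)^{-n}\le4$ and $1/p_1+1/p_2\le1$, Cauchy's formula and H\"older's inequality yield
\begin{align*}
|\Lambda_n(gh)|&\le4\big(M_{p_1}(g_0)M_{p_2}(h_1)+M_{p_1}(g_1)M_{p_2}(h_0)\big)\\
&\le Cn^{\theta-\eta}\|g\|_{p_1}\|h\|_{p_2}.
\end{align*}
Apply this term by term to a representation of $f_n$, and use $\Lambda_nf_n=1$.
\end{proof}

Define the Hardy norm by $\|g\|^p_{H^p}=\sup_{r<1}\int_{\partial\Omega}|g(r\zeta)|^p\,d\sigma(\zeta)$, where $\sigma$ is surface measure.

\begin{variant}\label{hardy}
Lemmas \ref{upper} and \ref{lower} hold for the Hardy spaces, with $\theta$ replaced by $\theta-1/q$.
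\end{variant}

\begin{proof}
Where $P\le\frac12$, parametrize the boundary by $(z,\sqrt{1-P(z)}\,e^{i\varphi})$. There $\sigma$ is comparable to Lebesgue measure in $(z,\varphi)$. On the rest of the boundary $f_n$ is exponentially small. So the upper bound follows from (\ref{laplace}).

For $z$ in $\Pi_0$ or $\Pi_1$ we have $\sqrt{1-P(z)}>1-1/n$. Monotonicity of means, applied to the dilates of $g$, therefore gives $\int_{\Pi_i}M_p(g(z,\cdot))^p\le C\|g\|_{H^p}^p$. By (\ref{slices}), the bounds for $M_p(g_0)$ and $M_p(g_1)$ improve by a factor $n^{-1/p}$. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem B]
The polynomials $f_n$ lie in the weak product. By the two Lemmas and the Variant, in either setting
\[ \|f_n\|_\odot\,/\,\|f_n\|_q\ \ge\ C^{-1}n^\eta(\log n)^{-1/q}\ \longrightarrow\ \infty . \]
If the weak product were closed, the open mapping theorem would make the two norms equivalent on it. So it is not closed, and by (0.2) the Nehari property fails as well.
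\end{proof}

\end{document}
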